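# On risk bounds for Stein's isotonized estimator of a covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stein's 1975 estimator of a normal covariance matrix modifies the sample eigenvalues by a singular formula and then repairs the result by pooling. We prove a finite sample oracle inequality for this estimator. If $p\le\gamma n$ with $\gamma<1$, then for every covariance matrix its risk under Stein's loss exceeds that of the best matrix with the sample eigenvectors by at most $C_\gamma\,p\log(2p)/n$. Nothing is assumed about the spectrum, and no estimator has a uniform bound smaller than $p/n$. In particular, Stein's original procedure is asymptotically optimal in high dimensions. We deduce that it dominates the sample covariance matrix when $C_\gamma\sqrt{n\log n}\le p\le\gamma n$, and we show that it does not when $2\le p\le c\sqrt n$. The proof treats the estimator as an isotonic regression whose noise is the score of the eigenvalue density.

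## 1. Introduction

Covariance estimation asks for a positive definite $p\times p$ matrix $\Sigma$ to be recovered from

$$S=\sum_{j=1}^n X_jX_j^{T},\qquad X_1,\dots,X_n\ \text{independent }N(0,\Sigma),\quad n\ge p .$$

We use Stein's loss and the corresponding risk,

$$L(\tilde\Sigma,\Sigma)=\operatorname{tr}(\tilde\Sigma\Sigma^{-1})-\log\det(\tilde\Sigma\Sigma^{-1})-p,\qquad R(\tilde\Sigma,\Sigma)=\mathbb E L(\tilde\Sigma,\Sigma).$$

Let $l_1>\dots>l_p$ be the eigenvalues of $S$, with unit eigenvectors $h_1,\dots,h_p$. This paper concerns matrices of the form

$$\sum_{i=1}^p \frac{l_i}{a_i}\,h_ih_i^T,\qquad a_i>0. \tag{1.1}$$

Every orthogonally equivariant estimator has this form. Three choices serve as benchmarks.

1. $a_i=n$ gives the sample covariance matrix $S/n$.
2. $a_i=\nu_i:=n+p+1-2i$ gives a minimax estimator [4, 20]. The minimax risk, found by James and Stein [7], is
$$R_{\rm mm}=\sum_{i=1}^p\{\log\nu_i-\mathbb E\log\chi^2_{n-i+1}\}\asymp p^2/n .$$
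3. $a_i=d_i:=l_i\,h_i^T\Sigma^{-1}h_i$ minimizes the loss over (1.1) for every sample. This choice requires knowledge of $\Sigma$. We call it the oracle and write $R^*(\Sigma)$ for its risk.

Stein [19, 20] proposed the denominators

$$\alpha_i=q+2l_i\sum_{j\ne i}\frac1{l_i-l_j},\qquad q:=n-p+1 .$$

These can be negative, and the ratios $l_i/\alpha_i$ can be out of order. He therefore added an isotonizing algorithm, described in detail in [12]. It works with groups of consecutive indices, starting from singletons.

- First, any group with $\sum\alpha_i\le0$ is merged with the preceding group, until none remains.
- Next, adjacent groups whose ratios $\sum l_i/\sum\alpha_i$ fail to decrease are merged, until none remain.
- Finally, each $h_i$ receives the ratio of its group as eigenvalue.

We denote the resulting estimator by $\hat\Sigma$.

This estimator has long been a standard of comparison in simulations, but the pooling has obstructed its analysis [10, 16]. We address two questions. Is $\hat\Sigma$ optimal when the dimension is large? Does it dominate $S/n$?

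### 1.1. An upper bound on the risk of $\hat\Sigma$

Theorem 2.1 states that for $p\le\gamma n$ and every $\Sigma$,

$$R(\hat\Sigma,\Sigma)\le R^*(\Sigma)+C_\gamma\,\frac{p\log(2p)}{n}. \tag{1.2}$$

When $p$ is proportional to $n$, the minimax risk is of order $p$, while the remainder in (1.2) is of order $\log p$.

Earlier work falls into two groups. The first concerns Stein's estimator and its close relatives. Lin and Perlman [12] documented its performance by simulation. Haff [6] derived a related order-constrained estimator variationally. Sheena and Takemura [18] showed that equivariant estimators which do not preserve order are inadmissible. The closest work is that of Rajaratnam and Vincenzi [16], who studied the unbiased estimate of risk and identified isotonization as the main source of the risk reduction. To our knowledge, neither an oracle inequality nor high-dimensional optimality has been proved for $\hat\Sigma$.

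The second group constructs other estimators by random matrix theory. Ledoit and Péché [9] found the limit of the oracle. Ledoit and Wolf [10] observed that Stein's formula resembles this limit, with an unsmoothed Stieltjes transform in place of the limiting one. They obtained asymptotically optimal estimators by estimating that transform consistently [10, 11]. These results allow non-normal data, but they assume a bounded and convergent population spectrum and are accurate to $o(p)$. Lin and Pan [13] obtained rates for such smoothed estimators under regularity conditions on the spectrum. Optimal shrinkage in spiked models is treated in [5]. Inequality (1.2) holds for all spectra, and for the original procedure, which has no tuning parameter.

Our method comes from the risk bounds for isotonic regression of Chatterjee, Guntuboyina and Sen [2], who build on [14, 23]. They bound the risk by degrees of freedom, using the projection inequality and Stein's lemma. They also cut the index set into pieces on which the signal varies little, and pay a logarithm for each piece by means of the min–max formula and a maximal inequality.

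We follow this plan with $\alpha_i/l_i$ as the observations. The noise is now dependent and has infinite variance, so their martingale argument is unavailable. The main new fact is deterministic: the eigenvalues cannot be crowded, at any scale, near a place where the isotonic fit jumps. The singular part of the noise has to be controlled only at those places.

### 1.2. On minimaxity and domination

Theorem 5.1 shows that every estimator $\tilde\Sigma$ satisfies

$$\sup_\Sigma\{R(\tilde\Sigma,\Sigma)-R^*(\Sigma)\}\ge p/n .$$

Thus (1.2) is optimal up to the logarithm. For $2\le p\le\gamma n$ and large $n$ we also prove that

$$c\,\frac pn\le \sup_\Sigma R(\hat\Sigma,\Sigma)-R_{\rm mm}\le C_\gamma\frac{p\log (2p)}n .$$

So $\hat\Sigma$ is not exactly minimax, but the ratio of its maximum risk to $R_{\rm mm}$ tends to one as $p\to\infty$. The risk of $S/n$ exceeds $R_{\rm mm}$ by an amount of order $p^3/n^2$. Domination of $S/n$ therefore begins at $p\approx\sqrt n$, up to a factor $\sqrt{\log n}$.

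### 1.3. Organization of the paper

Section 2 states the main theorem and reduces it to three lemmas. Section 3 contains the deterministic analysis of the fit, and Section 4 bounds its degrees of freedom. Section 5 gives the lower bound for all estimators. Section 6 treats minimaxity and domination.

## 2. A risk bound for Stein's estimator

We first identify $\hat\Sigma$ as a least squares projection. Put $x_i=\log l_i$, so that

$$\alpha_i=n+\sum_{j\ne i}\coth\frac{x_i-x_j}2 . \tag{2.1}$$

Let $\psi$ minimize $\sum_i l_i(\alpha_i/l_i-\psi_i)^2$ subject to $\psi_1\le\dots\le\psi_p$. From now on, $a_i:=l_i\psi_i$.

A *block* is a maximal interval of indices on which $\psi$ is constant. An index $k\in\{0,\dots,p\}$ is a *knot* if $k\in\{0,p\}$ or $\psi_k<\psi_{k+1}$. By [17, Chapter 1],

$$\psi_i=\min_{v\ge i}\max_{u\le i}\frac{\alpha_u+\dots+\alpha_v}{l_u+\dots+l_v}, \tag{2.2}$$

and

$$\sum_{i\le k}(\alpha_i-a_i)\ge0\quad\text{for all }k,\text{ with equality at knots.} \tag{2.3}$$

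The sums $\sum_{i\le v}\alpha_i$ are positive by (2.1), so $\psi_1>0$.

Stein's algorithm produces exactly these $a_i$. To see this, we check inductively that each of its groups lies inside a block. By (2.3), the ratio $\sum\alpha_i/\sum l_i$ is at least the block value for a group that begins a block. It is at most the block value for a group that ends one. Hence a group with $\sum\alpha_i\le0$ does not begin a block, and adjacent groups in different blocks are correctly ordered. So no merger crosses a knot. At termination the ratios $\sum\alpha_i/\sum l_i$ increase, and the same two inequalities force them to equal the block values.

**Theorem 2.1.** *For every $\gamma\in(0,1)$ there is a constant $C_\gamma$ such that (1.2) holds for all $1\le p\le\gamma n$ and all positive definite $\Sigma$.*

In Sections 2–4 we assume $p\le\gamma n$ unless stated otherwise. The constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $\gamma$.

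Let $W=\Sigma^{-1/2}S\Sigma^{-1/2}$. The loss of (1.1) is

$$\sum_i\Big(\frac{d_i}{a_i}+\log a_i-1\Big)-\log\det W . \tag{2.4}$$

The $d_i$ are the diagonal entries of $S^{1/2}\Sigma^{-1}S^{1/2}$ in the basis $(h_i)$. They therefore sum to $\operatorname{tr}W$ and lie between the extreme eigenvalues of $W$.

With probability at least $1-2e^{-s^2/2}$, all eigenvalues of $W^{1/2}$ are within $\sqrt p+s$ of $\sqrt n$ [3, Theorem II.13]. Hence $\mathbb E\|W/n-I\|_{\rm op}^2\le Cp/n$, and the event

$$\mathcal G=\{\text{all eigenvalues of }W/n\text{ lie in }[(1-\sqrt\gamma)^2/4,\,9]\}$$

has probability at least $1-2e^{-cn}$.

Now $\operatorname{tr}W$ is a chi-square variable and $\det W$ is a product of such variables. So (2.4) has second moment $O(n^4)$ whenever all denominators lie in $[cn,Cn]$. For such estimators, the Cauchy–Schwarz inequality gives

$$\mathbb E[L\,1_{\mathcal G^c}]\le C/n. \tag{2.5}$$

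**Remark 2.1 (Asymptotic optimality).** The loss of $\hat\Sigma$ is never smaller than that of the oracle. Theorem 2.1 thus shows that the difference of the normalized losses $L/p$ tends to zero in $L^1$, at rate $\log(2p)/n$ and uniformly in $\Sigma$. No orthogonally equivariant estimator improves on the normalized risk of $\hat\Sigma$ by more than this amount at any $\Sigma$.

**Remark 2.2 (Scope).** The proof uses normality and $\gamma<1$. We do not know whether the logarithm in (1.2) is needed.

**Example 2.2 (Spiked covariance matrices).** Suppose that $\Sigma$ has an eigenvalue of multiplicity at least $p-r$. Then, whatever the other eigenvalues are,

$$R(\hat\Sigma,\Sigma)\le C\,\frac{p\,\{r+\log(2p)\}}n .$$

To prove this, let $\tau_1\ge\dots\ge\tau_p$ be the eigenvalues of $\Sigma$. Put $\tilde\Sigma=\sum\tau_ih_ih_i^T$ and $M=\Sigma^{1/2}\tilde\Sigma^{-1}\Sigma^{1/2}$. Then $\det M=1$ and $\operatorname{rank}(M-I)\le2r$. Von Neumann's trace inequality gives $\operatorname{tr}(WM)\le\operatorname{tr}W$.

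On $\mathcal G$ we have $l_i\asymp n\tau_i$, so the eigenvalues of $M$ lie in $[c,C]$. Therefore

$$c\|M-I\|_F^2\le\operatorname{tr}(M-I)\le\operatorname{tr}\{(I-W/n)(M-I)\}\le\sqrt{2r}\,\|W/n-I\|_{\rm op}\|M-I\|_F .$$

It follows that $L(\tilde\Sigma,\Sigma)\le C\|M-I\|_F^2\le Cr\|W/n-I\|_{\rm op}^2$ on $\mathcal G$. Off $\mathcal G$, compare the oracle with $S/n$ and use (2.5). This gives $R^*(\Sigma)\le C(rp+1)/n$, and (1.2) yields the claim.

### 2.1. Proof of Theorem 2.1

The eigenvalues have a density $\pi(l)$ proportional to

$$\prod_i l_i^{(n-p-1)/2}\prod_{i<j}(l_i-l_j)\;\mathcal I(l),\qquad \mathcal I(l)=\int_{O(p)}\exp\Big(-\frac12\sum_il_ih_i^T\Sigma^{-1}h_i\Big)dH . \tag{2.6}$$

Here $dH$ is Haar measure, and the integrand is proportional to the conditional density of $H=(h_1,\dots,h_p)$ given $l$ [15, Section 3.2]. Define

$$b_i=\mathbb E(d_i\mid l),\qquad\theta_i=\frac{b_i}{l_i}=-2\frac{\partial\log\mathcal I}{\partial l_i},\qquad \xi_i=\alpha_i-b_i .$$

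The function $\log\mathcal I$ is convex and symmetric. Comparing its gradient at $l$ and at a transposition of $l$ gives

$$\theta_1\le\dots\le\theta_p .$$

This is closely related to the result of [18]. So $\alpha_i/l_i=\theta_i+\xi_i/l_i$ is a correctly specified isotonic model.

Write $\partial_i=\partial/\partial x_i$. By (2.6), $\xi_i/2$ is the $i$th partial derivative of the log density of $x$. This density vanishes on the boundary of $\{x_1>\dots>x_p\}$. Integration by parts gives Stein's identity

$$\mathbb E\,\xi_if(x)=-2\,\mathbb E\,\partial_if(x). \tag{2.7}$$

It holds for locally Lipschitz $f$ such that $f$ and $\partial_if$ are bounded by a polynomial in $|x|$ and $l$.

The role of the degrees of freedom is played by

$$D(\Sigma):=\mathbb E\sum_i\xi_i\log(a_i/n).$$

We need three lemmas. The first is deterministic and is proved in Section 3. The third is proved in Section 4.

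**Lemma 2.3.** *Let $n\ge p$ be arbitrary and put $a_\pm=(\sqrt{n+1}\pm\sqrt p)^2$.*

1. *For every $i$, $a_-\le a_i\le a_+$.*
2. *At every knot $0<k<p$, $l_k/l_{k+1}\ge1+(pa_+)^{-1/2}$.*
3. *If $\{u,\dots,v\}$ is a block with $N$ elements, then $x_u-x_v\le4\sqrt{N/q}$.*

**Lemma 2.4.** $\ \mathbb E\sum_i(\sqrt{d_i}-\sqrt{a_i})^2\le4p+2D(\Sigma)$.

**Lemma 2.5.** $\ D(\Sigma)\le Cp\log(2p)$.

*Proof of Lemma 2.4.* By (2.3) and summation by parts,

$$\sum_i(\alpha_i-a_i)\log\psi_i=0,\qquad\sum_i(\alpha_i-a_i)\log\theta_i\le0 .$$

Since $\theta_i/\psi_i=b_i/a_i$, it follows that

$$\sum_i(b_i-a_i)\log\frac{b_i}{a_i}\le\sum_i\xi_i\log\frac{a_i}n-\sum_i\xi_i\log\frac{b_i}n .$$

Differentiating under the integral in (2.6) gives $2\partial_i\log b_i=2-\operatorname{Var}(d_i\mid l)/b_i$. Identity (2.7) applies to $\log(b_i/n)$, because $h_i^T\Sigma^{-1}h_i$ stays in a compact subset of $(0,\infty)$. We obtain

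$$\mathbb E\sum_i(b_i-a_i)\log\frac{b_i}{a_i}+\mathbb E\sum_i\frac{(d_i-b_i)^2}{b_i}\le 2p+D(\Sigma).$$

The summands are at least $(\sqrt{b_i}-\sqrt{a_i})^2$ and $(\sqrt{d_i}-\sqrt{b_i})^2$ respectively. The lemma follows. ∎

*Proof of Theorem 2.1.* By (2.4), the loss of $\hat\Sigma$ exceeds that of the oracle by

$$\sum_i\Big(\frac{d_i}{a_i}-1-\log\frac{d_i}{a_i}\Big).$$

Lemma 2.3 gives $(1-\sqrt\gamma)^2\le a_i/n\le9$. On $\mathcal G$ we also have $d_i\asymp n$, so the excess is at most $Cn^{-1}\sum(\sqrt{d_i}-\sqrt{a_i})^2$. Apply Lemmas 2.4 and 2.5 on $\mathcal G$, and (2.5) on its complement. ∎

## 3. The knots of the isotonic fit

Everything in this section is deterministic. Let $k$ be a knot and let $\vartheta>0$ satisfy $\psi_k\le\vartheta\le\psi_{k+1}$, where $\psi_0=0$ and $\psi_{p+1}=\infty$.

By (2.3), the sums of $\vartheta l_j-\alpha_j$ over $\{u,\dots,k\}$ are nonnegative, and those over $\{k+1,\dots,v\}$ are nonpositive. Hence

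$$\Psi(G):=\sum_j(\vartheta l_j-\alpha_j)G_j\ge0 \tag{3.1}$$

whenever

$$0\le G_1\le\dots\le G_k\qquad\text{and}\qquad G_{k+1}\le\dots\le G_p\le0. \tag{3.2}$$

We apply this to resolvents with a pole in the gap at $k$. The algebra is that of Stieltjes's electrostatic description of the zeros of Laguerre polynomials.

### 3.1. Proof of Lemma 2.3

Put $l_0=\infty$ and $l_{p+1}=0$. For $t\in(l_{k+1},l_k)$, let $G_j=1/(l_j-t)$ and $m=\sum G_j$. Symmetrizing the double sum gives

$$\sum_j\alpha_jG_j=qm-t\Big(m^2-\sum_jG_j^2\Big).$$

After multiplication by $t$, inequality (3.1) becomes

$$p\vartheta t+(\vartheta t-q)\,tm+(tm)^2-t^2\sum_jG_j^2\ge0 .$$

The function $2tm+\vartheta t-q$ is negative near the left end of the gap and positive near the right end. This remains true for $k=0$ and $k=p$. At a zero of this function,

$$\tfrac14(\vartheta t-q)^2+t^2\sum_j(l_j-t)^{-2}\le p\vartheta t. \tag{3.3}$$

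Dropping the second term and solving for $\sqrt{\vartheta t}$ gives $a_-\le\vartheta t\le a_+$. Keeping only the term $j=k$ then gives part 2. For part 1, take $\vartheta=\psi_i$ and use the knots at the two ends of the block containing $i$. The corresponding points $t$ lie on opposite sides of $l_i$.

For part 3, consider the weighted averages of $\alpha_i/l_i$ over initial segments of the block. By (2.3), each is at least the average over the whole block. This property is preserved if we subtract

$$2\sum_{j\notin\{u,\dots,v\}}\frac1{l_i-l_j},$$

which is nondecreasing in $i$ on the block. What remains is Stein's sequence for the $N$ eigenvalues $l_u,\dots,l_v$ alone, with the same $q$. Its isotonic fit is therefore constant. Part 1, applied to this smaller problem, gives

$$x_u-x_v\le2\log\frac{\sqrt{q+N}+\sqrt N}{\sqrt{q+N}-\sqrt N}=4\operatorname{arsinh}\sqrt{N/q}\le4\sqrt{N/q}.\qquad∎$$

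### 3.2. A local scale

We now choose the lengths of the pieces into which the spectrum will be cut. Put $\lambda=q/144$ and $\sigma(s,y)=y+\sqrt{s^2+y^2}$, and define

$$\eta(t)=\inf\Big\{y>0:\ \sum_j\sigma(t-x_j,y)^{-2}\le\lambda\Big\}.$$

This is a Lipschitz variant of a function used by Biane [1] for free convolution.

**Lemma 3.1.**

1. *The value $\eta(t)$ is a 1-Lipschitz function of $(t-x_j)_{j\le p}$ in the maximum norm. Where $\eta>0$, it is smooth and $|\eta''|\le C/\eta$.*
2. *We have $\eta\le6\sqrt{p/q}\le C$ and $\eta(x_i)\ge6/\sqrt n$. If $i$ belongs to the block $\{u,\dots,v\}$, then $x_u-x_v\le\eta(x_i)$.*
3. *If $\eta=\eta(t_0)>0$ and $|t-t_0|\le5\eta$, then*
$$\sum_j(|x_j-t|+\eta)^{-2}\le Cn,\qquad\#\{j:|x_j-t_0|\le5\eta\}\le Cn\eta^2. \tag{3.4}$$
4. $\int\eta(t)\,dt\le Cp/n$.

*Proof.* The Lipschitz property follows from $|\partial_s\sigma|\le1\le\partial_y\sigma$. The $y$-derivative of $\sum\sigma^{-2}$ is at most $-2\sum\sigma^{-3}$. Its second derivatives are $O(\sum\sigma^{-4})=O(y^{-1}\sum\sigma^{-3})$. Implicit differentiation completes part 1.

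The first two bounds in part 2, and part 3, follow from $2y\le\sigma(s,y)\le|s|+2y$. For a block with $N$ elements, the same inequality and Lemma 2.3 give

$$x_u-x_v+2\eta(x_i)\ge\sqrt{N/\lambda}\ge3(x_u-x_v),$$

which completes part 2.

For part 4, put

$$f(t,y)=\frac1\lambda\sum_j\frac y{(t-x_j)^2+y^2}.$$

The region $\{0<y<\eta(t)\}$ is contained in the bounded semialgebraic set $\Omega=\{y>0,\ f>y\}$. Let $\Omega'$ be the rest of the upper half-plane and let $\Gamma$ be the common boundary. Write $\partial_{\mathbf n}$ for the normal derivative out of $\Omega$.

The function $f$ is harmonic near the closure of $\Omega'$. It vanishes on the real part of the boundary of $\Omega'$ and equals $y$ on $\Gamma$. Green's formula gives

$$|\Omega|+\int_{\Omega'}|\nabla f|^2=\int_\Gamma(y\,\partial_{\mathbf n}y-f\,\partial_{\mathbf n}f)=\int_\Gamma(f\,\partial_{\mathbf n}y-y\,\partial_{\mathbf n}f).$$

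The field $f\nabla y-y\nabla f$ is divergence free in $\Omega'$ and vanishes on the real part of its boundary. Its flux through a large semicircle tends to $\pi p/\lambda$. Hence $|\Omega|\le\pi p/\lambda$. ∎

### 3.3. The eigenvalues near a knot

Fix a smooth even function $\chi$ that equals $1$ on $[0,\frac12]$, is nonincreasing on $[0,\infty)$ and vanishes on $[1,\infty)$. Let $g(s)=\coth(s/2)-2/s$. This function is smooth and odd, and $|g'|+|g''|\le C/(1+s^2)$. A smoothed version of (2.1) is

$$A(t,y)=n+\sum_j\Big\{g(t-x_j)+2\,\frac{1-\chi((t-x_j)/y)}{t-x_j}\Big\}.$$

For $0<y\le C$, the first and second partial derivatives of the $j$th summand are, respectively,

$$O\big((|t-x_j|+y)^{-2}\big)\qquad\text{and}\qquad O\big(y^{-1}(|t-x_j|+y)^{-2}\big). \tag{3.5}$$

**Lemma 3.2.** *For every $i$,*

$$|a_i-A(x_i,\eta(x_i))|\le Cn\eta(x_i). \tag{3.6}$$

*For every knot $0<k<p$ there is a point $t_k\in(x_{k+1},x_k)$ such that*

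$$\#\{j:|x_j-t_k|\le y\}\le Cn\eta(x_k)\,y\qquad\text{for all }0<y\le\eta(x_k)/2. \tag{3.7}$$

*Proof.* Let $i$ belong to the block $\{u,\dots,v\}$. Put

$$\vartheta=\psi_i,\qquad\eta=\eta(x_i),\qquad\rho=n\eta,\qquad\beta=a_i-A(x_i,\eta).$$

Note that $\rho^2\ge n$. Set $x_0=\infty$ and $x_{p+1}=-\infty$. Let $k$ be $u-1$ or $v$, and let $t\in(x_{k+1},x_k)$ satisfy $|t-x_i|\le2\eta$. For $z=y\sqrt{-1}$ with $0\le y\le\eta$, define

$$s_j=x_j-t,\qquad G^z_j=\frac{\chi(s_j/\eta)}{s_j-z},\qquad K_j=\frac{1-\chi(s_j/\eta)}{s_j-z},\qquad m_z=\sum_jG_j^z .$$

*Step 1: a quadratic identity.* We claim that

$$\Psi(G^z)=m_z^2-\sum_j(G^z_j)^2+\{\beta+O(\rho)\}\,m_z+O(\rho^2). \tag{3.8}$$

Drop the superscript and put $U(x)=\vartheta e^x-n-\sum_jg(x-x_j)$. By (2.1),

$$\Psi(G)=\sum_jU(x_j)G_j-\sum_{j\ne r}\frac{G_j-G_r}{s_j-s_r}.$$

Since $\vartheta e^{x_i}=a_i\le9n$, we have $|U'|\le Cn$ within distance $3\eta$ of $x_i$. Also $|s_jG_j|\le1$. By (3.4), the first sum is $U(t)m_z+O(\rho^2)$.

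Because $G_j+K_j=1/(s_j-z)$,

$$-\frac{G_j-G_r}{s_j-s_r}=G_jG_r+G_jK_r+K_jG_r+E_{jr},\qquad E_{jr}=K_jK_r+\frac{K_j-K_r}{s_j-s_r}.$$

The remainder $E_{jr}$ is always $O(\eta^{-2})$. It vanishes if both $|s_j|$ and $|s_r|$ are at least $\eta$. If $|s_j|<\eta$ and $|s_r|\ge2\eta$, then

$$E_{jr}=-\frac{\chi(s_j/\eta)}{(s_j-s_r)(s_r-z)}=O(s_r^{-2}).$$

So (3.4) gives $\sum_{j\neq r}|E_{jr}|=O(\rho^2)$. It also gives $\sum_j|G_jK_j|=O(n)=O(\rho^2)$.

The coefficient of $m_z$ is thus $U(t)+2\sum K_j$. At $z=0$ this equals $\vartheta e^t-A(t,\eta)$. By (3.4) and (3.5), changing $z$ to $0$ and then $t$ to $x_i$ costs $O(\rho)$. This proves (3.8).

*Step 2: the choice of $t$.* The vector $G^0$ satisfies (3.2), so $\Psi(G^0)\ge0$.

Take $k=u-1$. As $t\downarrow x_u$, $m_0\to-\infty$. If $x_u+\eta<x_{u-1}$, then $m_0\ge0$ at $t=x_u+\eta$. Otherwise $m_0\to\infty$ as $t\uparrow x_{u-1}$. In both cases $m_0=-\rho$ at some $t$ in the gap within $\eta$ of $x_u$. By Lemma 3.1, this $t$ is within $2\eta$ of $x_i$. Then (3.8) gives $\beta\le C\rho$.

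In the same way, for $k=v$ there is a permitted $t$ with $m_0=\rho$. This gives $\beta\ge-C\rho$ and proves (3.6). For this second $t$, (3.8) now shows that

$$\Psi(G^0)+\sum_j(G_j^0)^2\le C\rho^2. \tag{3.9}$$

*Step 3: all smaller scales.* Keep $k=v$ and this $t$. Let $F_z(s)=\chi(s/\eta)/(s-z)$. For $s\ne0$,

$$|F_z'(s)|\le\frac{|\chi'(s/\eta)|}{\eta|s|}+\frac{\chi(s/\eta)}{s^2}=-F_0'(s).$$

Hence $G^0-\operatorname{Re}(\omega G^z)$ satisfies (3.2) for every complex $\omega$ with $|\omega|=1$. It follows that $|\Psi(G^z)|\le\Psi(G^0)$.

Since also $|G_j^z|\le|G^0_j|$, relations (3.6), (3.8) and (3.9) give $|m_z|^2\le C\rho|m_z|+C\rho^2$. Thus $|m_z|\le C\rho$. Finally, for $0<y\le\eta/2$,

$$\operatorname{Im}m_z\ge\frac{\#\{j:|s_j|\le y\}}{2y}.$$

Taking $i=v=k$ proves (3.7). ∎

## 4. The quantity $D(\Sigma)$

This section proves Lemma 2.5. The next lemma takes the place of the martingale inequality in [2]. It uses a change of variables familiar from the study of log-gases; see [8]. For a Lipschitz function $f$, put

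$$Q(f)=n\sum_if(x_i)^2+\sum_{i<j}\Big(\frac{f(x_i)-f(x_j)}{x_i-x_j}\Big)^2+\sum_i|f'(x_i)| .$$

Call an interval *occupied* if it contains some $x_i$.

**Lemma 4.1.** *Let $f$ be a nonrandom Lipschitz function that vanishes outside a compact interval $J$ and satisfies $|f|+|f'|\le\frac12$. Then*

$$\mathbb E\Big[\exp\Big\{\frac12\sum_i\xi_if(x_i)-5Q(f)\Big\}1\{J\text{ occupied}\}\Big]\le\mathbb P(J\text{ occupied}).$$

*Proof.* The map $T(s)=s\{1+f(\log s)\}$ has derivative in $[\frac12,\frac32]$. It is an increasing bijection of $(0,\infty)$ that preserves $e^J$. Apply it to each eigenvalue.

Write $f_i=f(x_i)$, $f_i'=f'(x_i)$ and $f_{ij}=(l_if_i-l_jf_j)/(l_i-l_j)$. Then $|f_{ij}|\le\frac12$. By (2.6) and the convexity of $\log\mathcal I$,

$$\log\frac{\pi(Tl)\prod_iT'(l_i)}{\pi(l)}\ge\frac{n-p-1}2\sum_i\log(1+f_i)+\sum_{i<j}\log(1+f_{ij})+\sum_i\log(1+f_i+f_i')-\frac12\sum_ib_if_i .$$

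The linear terms on the right add up to $\frac12\sum\xi_if_i+\sum f_i'$. For the remainder, use $|\log(1+s)-s|\le s^2$ when $|s|\le\frac12$, together with

$$|f_{ij}|=\Big|f_i+\frac{f_i-f_j}{e^{x_i-x_j}-1}\Big|\le|f_i|+\frac{|f_i-f_j|}{x_i-x_j}\qquad(i<j).$$

The right side is then at least $\frac12\sum\xi_if_i-5Q(f)$. Exponentiate, and integrate against $\pi$ over the event that $J$ is occupied. This event is invariant under $T$. ∎

For $t\in\mathbb R$, define the window $V_t=[t-\eta(t)/3,\ t+\eta(t)/3]$. Each window costs one logarithm.

**Lemma 4.2.** *There is a random variable $Y\ge0$ with $\mathbb EY\le C\log(2p)$ for which the following holds almost surely. Let $V_t$ be occupied, and let $F$ be any $C^2$ function supported in $V_t$ with $|F''|\le\eta(t)^{-2}$. Let $k$ be either $0$ or a knot with $x_k,x_{k+1}\in V_t$. Then*

$$\sum_{i>k}\xi_iF(x_i)\le Cn\eta(t)\,Y .$$

*Proof.* We first build a countable nonrandom family of functions. Let $y$ range over the powers of two in $[n^{-1/2},12\sqrt{p/q}]$. There are at most $C\log(2p)$ of these. Put $\delta=c_1/(ny)$, where $c_1\le1$ is a small constant chosen below. Then $\delta\le\min(y,1)$.

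For $J=[ry,(r+2)y]$ with $r\in\mathbb Z$, for $z\in(\delta\mathbb Z\cap J)\cup\{\infty\}$, and for integers $m\ge1$, consider

$$\phi(x)=\pm\frac1m\sin\Big(\frac{\pi m(x-ry)}{2y}\Big)\,1_J(x)\,\min\Big\{1,\frac{(z-x)_+}\delta\Big\}.$$

Each $\delta\phi/8$ satisfies the assumptions of Lemma 4.1. Define

$$Z=\sum_\phi m^{-2}\exp\Big\{\frac\delta{16}\sum_i\xi_i\phi(x_i)-5Q(\delta\phi/8)\Big\}1\{J\text{ occupied}\}.$$

For each $y$, at most $3p$ intervals $J$ are occupied, and each $J$ has at most $Cp$ values of $z$. So $\mathbb EZ\le Cp^3$. By Jensen's inequality, $Y:=\log(2p)+\log(1+Z)$ has the required mean. Whenever $J$ is occupied,

$$\sum_i\xi_i\phi(x_i)\le Cny\,\{Y+\log m+Q(\delta\phi/8)\}. \tag{4.1}$$

Now fix $t$, $F$ and $k$, and write $\eta=\eta(t)$. On $V_t$, the function $\eta(\cdot)$ lies between $2\eta/3$ and $4\eta/3$. Since $V_t$ is occupied, $\eta\ge n^{-1/2}$. We can therefore choose $y\in[\eta,2\eta)$ and $J\supset V_t$ from the family.

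If $k=0$, take $z=\infty$. Otherwise, (3.7) shows that $[t_k-2\delta,t_k+2\delta]$ contains no $x_i$, provided $c_1$ is small enough. In that case take $z\in\delta\mathbb Z\cap[t_k,t_k+\delta)$. With either choice, the last factor of $\phi$ equals $1\{i>k\}$ in a neighbourhood of each $x_i$.

We claim that $Q(\delta\phi/8)\le C\log(2p)$ for all $m$. Let $N\le Cn\eta^2$ be the number of $x_i$ in $J$. Without its last factor, $\phi$ is bounded by $1$ and has Lipschitz constant at most $2/\eta$.

Set aside the pairs $i\le k<j$ with $x_i-x_j\le\eta/3$. For every other pair, the divided difference of $\phi$ is $O(1/(|x_i-x_j|+\eta))$. It vanishes unless one of the two points lies in $J$. By (3.4), these pairs and the two single sums in $Q$ contribute at most

$$C(\delta^2nN+\delta N/\eta)\le C .$$

A pair that was set aside has $x_i-x_j\in(s/2,s]$ for some $s\in\{\eta/3,\eta/6,\dots\}$ with $s\ge\delta$. Both of its points are within $s$ of $t_k$. By (3.7), there are at most $C(n\eta s)^2$ such pairs for each $s$. They contribute at most $C\delta^2n^2\eta^2\le C$. Since $\eta/\delta\le Cp$, there are at most $C\log(2p)$ values of $s$. This proves the claim.

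Finally, expand $F$ in its sine series on $J$, with coefficients $F_m$. Parseval's identity gives $\sum m^4F_m^2\le C$, and hence

$$\sum_mm|F_m|(1+\log m)\le C .$$

Apply (4.1) with the sign of $F_m$, multiply by $m|F_m|$, and sum over $m$. ∎

*Proof of Lemma 2.5.* We first remove a smooth part from $\log(a_i/n)$. Fix a smooth, compactly supported function $\Lambda$ on $\mathbb R$ that equals $\log$ on $[(1-\sqrt\gamma)^2,9]$. On $\{\eta>0\}$, define

$$w(t)=\Lambda\big(A(t,\eta(t))/n\big).$$

Lemma 3.1 and (3.5) give $|w'|\le C$ and $|w''|\le C/\eta$.

The same estimates show that $w(x_i)$, viewed as a function of the whole vector $x$, satisfies $|\partial_i\{w(x_i)\}|\le C$. Indeed, it depends on $x_i$ only through the differences $x_i-x_j$ and through $\eta(x_i)$, and these are 1-Lipschitz in $x_i$. So (2.7) gives

$$\mathbb E\sum_i\xi_iw(x_i)\le Cp. \tag{4.2}$$

Put $\varepsilon_i=\log(a_i/n)-w(x_i)$. By (3.6), $|\varepsilon_i|\le C\eta(x_i)$.

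We split this remainder among the windows. Let $\omega$ be a smooth probability density supported in $[-\frac14,\frac14]$. Define

$$\zeta_t(x)=\frac1{\eta(x)}\,\omega\Big(\frac{x-t}{\eta(x)}\Big)$$

where $\eta(x)>0$, and $\zeta_t(x)=0$ elsewhere. Then $\int\zeta_t(x_i)\,dt=1$ for each $i$. By Lemma 3.1, $\zeta_t$ is supported in $V_t$ and $|\zeta_t^{(j)}|\le C\eta(t)^{-1-j}$ for $j=0,1,2$.

Suppose that $x_u,\dots,x_v$ are the points in $V_t$, and write $\eta=\eta(t)$. For $u\le i\le v$,

$$\varepsilon_i=P(x_i)+\sum_{k=u}^{v-1}\Delta_k1\{i>k\},$$

where

$$P(x)=\log(\psi_u/n)+x-w(x),\qquad\Delta_k=\log(\psi_{k+1}/\psi_k).$$

Since $P(x_u)=\varepsilon_u$, we have $|P^{(j)}|\le C\eta^{1-j}$ on $V_t$ for $j=0,1,2$. The $\Delta_k$ are nonnegative and vanish except at knots. Their sum is $\varepsilon_v-P(x_v)\le C\eta$.

Lemma 4.2 applies to constant multiples of $\zeta_tP$ and of $\eta\zeta_t$. It gives

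$$\sum_i\xi_i\zeta_t(x_i)\varepsilon_i\le Cn\eta(t)Y .$$

This is trivially true when $V_t$ is not occupied. Integrating over $t$ and using part 4 of Lemma 3.1, we obtain $\sum_i\xi_i\varepsilon_i\le CpY$. Take expectations and add (4.2). ∎

## 5. Minimax optimality of the bound

We now show that the factor $p/n$ in (1.2) cannot be improved by any method.

**Theorem 5.1.** *For all $n\ge p$ and every estimator $\tilde\Sigma$, equivariant or not,*

$$\sup_\Sigma\{R(\tilde\Sigma,\Sigma)-R^*(\Sigma)\}\ge p/n .$$

The proof uses widely dispersed eigenvalues, a device taken from Takemura and Sheena [22]. We prove the form that we need.

Divide $\{1,\dots,p\}$ into consecutive groups $J_1,J_2,\dots$. Let $D_M$ be the diagonal matrix with entries $M^{-j}$ on $J_j$. Let $F$ be an invertible lower triangular matrix, and put $\Sigma_M=D_MFF^TD_M$. By Bartlett's decomposition [15, Section 3.2], we may take

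$$S=D_MXX^TD_M,\qquad X=FT .$$

Here $T$ is lower triangular with independent entries, $T_{ii}^2\sim\chi^2_{n-i+1}$, and the entries below the diagonal are standard normal. Let $X_{jj}$ be the diagonal submatrix of $X$ indexed by $J_j$.

**Lemma 5.2.** *Almost surely, as $M\to\infty$, the numbers $(M^{2j}l_i)_{i\in J_j}$ converge to the eigenvalues of $X_{jj}X_{jj}^T$. If all groups are singletons, then $d_i\to\sum_{r\ge i}T_{ri}^2$.*

*Proof.* Let $X^{(j)}$ consist of the rows of $X$ in $J_j$. The $l_i$ are the eigenvalues of $\sum_jM^{-2j}X^{(j)T}X^{(j)}$. If $v_i$ are its unit eigenvectors, then $d_i=|Tv_i|^2$.

For $i\in J_j$, the Courant–Fischer formula gives $l_i\asymp M^{-2j}$. Hence $X^{(r)}v_i\to0$ for $r<j$. Any subsequential limit of the orthogonal matrix $(v_1,\dots,v_p)$ is therefore block triangular, and so block diagonal.

Multiply the eigenvalue equation by $M^{2j}$ and restrict it to the coordinates in $J_j$, where the terms with $r<j$ vanish. In the limit it becomes the eigenvalue equation of $X_{jj}^TX_{jj}$. Both assertions follow. ∎

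*Proof of Theorem 5.1.* The loss is nonnegative, continuous and convex in the estimate, and has compact level sets. By the minimax theorem [21], $R_{\rm mm}$ is the supremum of the minimax risks over finite sets of covariance matrices.

Given $\epsilon>0$, choose a finite set $\mathcal K$ whose minimax risk is at least $R_{\rm mm}-\epsilon$. Take singleton groups. By invariance of the model and the loss, $D_M\mathcal KD_M$ has the same minimax risk as $\mathcal K$.

By (2.4), $R^*=\mathbb E\sum\log d_i-\mathbb E\log\det W$. Also $d_i\le\operatorname{tr}(TT^T)$. Lemma 5.2 and Fatou's lemma give, for each $\Sigma_0\in\mathcal K$,

$$\limsup_{M\to\infty}R^*(D_M\Sigma_0D_M)\le\sum_i\{\mathbb E\log\chi^2_{\nu_i}-\mathbb E\log\chi^2_{n-i+1}\}.$$

Let $M\to\infty$ and then $\epsilon\to0$. The supremum in the theorem is at least

$$\sum_i\{\log\nu_i-\mathbb E\log\chi^2_{\nu_i}\}\ge\sum_i\frac1{\nu_i}\ge\frac pn .$$

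Here we used $\log s-\Gamma'(s)/\Gamma(s)\ge1/(2s)$ and $\sum\nu_i=np$. ∎

## 6. Comparison with the sample covariance matrix

In the plane, shrinking a normal vector $Z$ to $(1-|Z|^{-2})_+Z$ increases the risk at distant means. Stein's estimator treats a close pair of eigenvalues in asymptotically the same way. The next theorem uses this effect for $\lfloor p/2\rfloor$ pairs at once.

**Theorem 6.1.** *There are universal constants $c,n_0>0$ such that, for $p\ge2$ and $n-p\ge n_0$,*

$$\sup_\Sigma R(\hat\Sigma,\Sigma)\ge R_{\rm mm}+c\,p/n .$$

*Proof.* By (2.2), each $a_i$ is locally Lipschitz in $x$. If $B$ is the block containing $i$, then almost everywhere

$$\partial_i\frac1{a_i}=\frac1{a_i}\Big\{\frac{l_i}{\sum_{j\in B}l_j}-1+\frac{\sum_{j\notin B}\sinh^{-2}((x_i-x_j)/2)}{2\sum_{j\in B}a_j}\Big\}.$$

For fixed $n$ and $p$, this is bounded by Lemma 2.3. So (2.4) and (2.7) give $R(\hat\Sigma,\Sigma)-R_{\rm mm}=\mathbb E\,\mathcal U$, where

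$$\mathcal U=\sum_i\Big\{\frac{\alpha_i}{a_i}-1+2\partial_i\frac1{a_i}+\log\frac{a_i}{\nu_i}\Big\}.$$

This is bounded below by a constant depending only on $n$ and $p$, because

$$\sum_i\frac{\alpha_i}{a_i}=q\sum_i\frac1{a_i}+2\sum_{i<j}\frac{\psi_i^{-1}-\psi_j^{-1}}{l_i-l_j}\ge0 .$$

Apply Lemma 5.2 with the pairs $J_j=\{2j-1,2j\}$, followed by a singleton if $p$ is odd. Put $n_j=n-2j+2$. Let $F$ be diagonal, with $F^2=\operatorname{diag}(1+2\beta n_j^{-1/2},1)$ on $J_j$, where $\beta$ is a constant chosen below.

For large $M$, no block meets two groups, by Lemma 2.3. The fit on each group is then the isotonic regression of that group alone. The contribution of the singleton to $\mathcal U$ tends to zero.

Fix a pair $J_j$. Let $\mu_1>\mu_2$ be the eigenvalues of $X_{jj}X_{jj}^T$, which is a $2\times2$ Wishart matrix with $n_j$ degrees of freedom. Put

$$\kappa=\frac{\mu_1+\mu_2}{\mu_1-\mu_2},\qquad\nu=n_j+p-2j\in[n_j,2n_j].$$

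The two values of $\alpha_i$ tend to $\nu\pm\kappa$, and the two values of $\nu_i$ are $\nu\pm1$. Almost surely, the pair is eventually pooled if and only if $\kappa^2>\nu$. Let $\mathcal U_j$ be its limiting contribution, and assume $\nu\ge6$.

If $\kappa^2<\nu$, then

$$\mathcal U_j=(\kappa^2-1)\Big\{\frac1{(\nu+\kappa)^2}+\frac1{(\nu-\kappa)^2}\Big\}+\log\frac{\nu^2-\kappa^2}{\nu^2-1}\ge(\kappa^2-1)\Big\{\frac2{\nu^2}-\frac1{\nu^2-\kappa^2}\Big\}\ge\frac{\kappa^2-1}{2\nu^2}.$$

If $\kappa^2>\nu$, the two denominators tend to $2\nu\mu_1/(\mu_1+\mu_2)$ and $2\nu\mu_2/(\mu_1+\mu_2)$. With $z=(\mu_1+\mu_2)^2/(4\mu_1\mu_2)\ge1$, we get

$$\mathcal U_j=\Big(2-\frac6\nu\Big)(z-1)-\log z-\frac4\nu+\log\frac{\nu^2}{\nu^2-1}\ge-\frac4\nu .$$

Combining the two cases,

$$\nu\,\mathbb E\,\mathcal U_j\ge\mathbb E\Big[\frac{\kappa^2-1}{4n_j}1\{\kappa^2<n_j\}\Big]-4\,\mathbb P(\kappa^2\ge n_j).$$

The right side depends only on $n_j$ and $\beta$. By the central limit theorem, $n_j/\kappa^2$ converges in distribution to $|Z|^2$ as $n_j\to\infty$, where $Z\sim N((\beta,0),I_2)$. So the right side tends to

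$$\tfrac14\mathbb E\big[|Z|^{-2}1\{|Z|>1\}\big]-4\,\mathbb P(|Z|\le1).$$

The first term is of order $\beta^{-2}$ and the second has Gaussian decay in $\beta$. Fix $\beta$ so that the difference is positive. Then $\mathbb E\,\mathcal U_j\ge c/n$ for every $j$, once $n_0$ is large enough. Fatou's lemma completes the proof. ∎

**Corollary 6.2.** *Let $2\le p\le\gamma n$. There are constants $C_\gamma$ and a universal $c>0$ such that:*

1. *$\sup_\Sigma R(\hat\Sigma,\Sigma)\le R_{\rm mm}+C_\gamma\,p\log(2p)/n$.*
2. *If $p\ge C_\gamma\sqrt{n\log n}$, then $R(\hat\Sigma,\Sigma)\le R(S/n,\Sigma)-p^3/(12n^2)$ for every $\Sigma$.*
3. *If $p\le c\sqrt n$, then $R(\hat\Sigma,\Sigma)>R(S/n,\Sigma)$ for some $\Sigma$.*

*Proof.* By (2.4) and (2.7), the estimator with denominators $\nu_i$ has risk $R_{\rm mm}+\mathbb E\sum(\alpha_i-\nu_i)/\nu_i$. By (2.1), the partial sums of $\alpha_i-\nu_i$ are nonnegative and the full sum is zero. Since $1/\nu_i$ increases, this risk is at most $R_{\rm mm}$, as shown in [4]. Hence $R^*(\Sigma)\le R_{\rm mm}$, and part 1 follows from Theorem 2.1.

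For every $\Sigma$,

$$R(S/n,\Sigma)-R_{\rm mm}=\sum_i\log\frac n{\nu_i}=-\frac12\sum_i\log\Big(1-\frac{(p+1-2i)^2}{n^2}\Big).$$

Since $\sum(p+1-2i)^2=p(p^2-1)/3$, this quantity lies between $p^3/(8n^2)$ and $p^3/\{6(n^2-p^2)\}$. Part 2 now follows from part 1, and part 3 from Theorem 6.1. ∎
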